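\documentclass{amsart}
\usepackage{amssymb}
\newcommand\R{\mathbf R}
\newcommand\Z{\mathbf Z}
\newcommand\m{\mathfrak m}
\newcommand\bT{\mathbf T}
\newcommand\bP{\mathbf P}
\newcommand\be{\mathbf e}
\newcommand\bp{\mathbf p}
\newcommand\BB{\mathbb B}
\newcommand\cost{\operatorname{cost}}
\newcommand\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title[Optimal energy growth for the quintic NLW]{Optimal energy growth of spacetime norms for the quintic wave equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35L71}

\begin{abstract}
Tao showed that solutions of $\Box u=u^5$ in $\R^{1+3}$ with energy $E$ have $L^4_tL^{12}_x$ norm at most $C(1+E)^{CE^{105/2}}$. We determine the exact growth rate of a family of scale-invariant Strichartz norms: for $12<q<\infty$ and $E\geq1$, the largest possible value of $\||\nabla|^{4/q-1/2}u\|_{L^q_{t,x}}$ is comparable to $E^{1/6}$. We also obtain $\|u\|_{L^8_{t,x}}^8\lesssim E^{2+\eps}$ and $\|u\|_{L^4_tL^{12}_x}\lesssim E^{2/3+\eps}$. No symmetry is assumed. The proof is an induction on the Lorentz invariant mass, driven by a sharp inequality for the collisions of a positive stress-energy tensor.
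\end{abstract}

\maketitle

\section{Introduction}

We consider real solutions of the defocusing energy-critical wave equation
\begin{equation}\label{nlw}
\Box u=u^5,\qquad \Box:=-\partial_t^2+\Delta,
\end{equation}
on $\R^{1+3}$, with conserved energy
$$E(u):=\int_{\R^3}\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac16u^6\,dx.$$
A \emph{classical solution} is a global smooth solution with compact support at each time. A \emph{finite energy solution} is one with data in $\dot H^1\times L^2$ that lies in $C^0_t\dot H^1_x\cap L^4_tL^{12}_x$. Global existence and scattering in these classes go back to \cite{struwe,grillakis,ss,bs,bg,nak}.

Bahouri and G\'erard \cite{bg} proved that $\|u\|_{L^4_tL^{12}_x}$ is bounded by a function of the energy, and Tao \cite{tao} gave the explicit bound $C(1+E)^{CE^{105/2}}$. Dodson \cite{dodson} later found a different exponential bound, assuming uniform control of $u$ in $L^2\cap\dot H^2$. For radial solutions one has $\|u\|^8_{L^8_{t,x}}\lesssim E^2$ by \cite{gsv}, and Tao tentatively conjectured polynomial growth in general. We prove this, and for a range of norms we find the optimal power.

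\begin{theorem}\label{main}
Let $E\geq1$ and $\eps>0$, and let $u$ be a finite energy solution of \eqref{nlw} with $E(u)\leq E$.

\textup{(i)} For $12<q<\infty$ and $2<s<\infty$,
\begin{equation}\label{optimal}
\big\||\nabla|^{\frac4q-\frac12}u\big\|_{L^q_{t,x}}\leq C_qE^{1/6},\qquad
\big\||\nabla|^{\frac4s-3}(u^6)\big\|_{L^s_{t,x}}\leq C_sE.
\end{equation}

\textup{(ii)} We have
\begin{equation}\label{quadratic}
\|u\|_{L^8_{t,x}}^8+\int_\R\iint\frac{u(t,x)^6u(t,y)^6}{|x-y|}\,dx\,dy\,dt\leq C_\eps E^{2+\eps}.
\end{equation}

\textup{(iii)} If $2<q\leq8$ and $\frac1q+\frac3r=\frac12$, then $\|u\|_{L^q_tL^r_x}\leq C_{q,\eps}E^{\frac{20-q}{6q}+\eps}$. In particular
$$\|u\|_{L^4_tL^{12}_x}\leq C_\eps E^{2/3+\eps}.$$
\end{theorem}

\begin{proposition}[Lower bounds]\label{lower}
For each $E\geq1$ there is a classical solution of energy at most $E$ for which both inequalities \eqref{optimal} can be reversed up to constants, and for which the two terms in \eqref{quadratic} are $\gtrsim E^{4/3}$ and $\gtrsim E^2$ respectively. There is another with $\|u\|_{L^4_tL^{12}_x}\gtrsim E^{1/4}$.
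\end{proposition}

Thus (i) is optimal, and the interaction term in (ii) is optimal up to $E^\eps$. For free waves the first norm in \eqref{optimal} can be as large as $E^{1/2}$, so the bound reflects the defocusing effect of the nonlinearity.

\begin{remark}
We do not determine the optimal exponents in the Lebesgue norms. The exponent for $\|u\|_{L^8}^8$ lies in $[4/3,2]$, and that for $\|u\|_{L^4_tL^{12}_x}$ lies in $[1/4,2/3]$. The analogy with gas dynamics \cite{serre} suggests $4/3$ for the former, but our method stops at $2$; see Remark \ref{beams}. Also, unlike \cite{tao}, we use compactness, and our multiplicative constants are not explicit.
\end{remark}

As in \cite{tao}, we use an induction in the style of Bourgain \cite{bourgain}, centred on a most concentrated bubble. We induct on the invariant mass $\m=(E^2-|P|^2)^{1/2}$, where $P$ is the momentum; this allows us to pass to the rest frame at each step, a normalisation familiar from \cite{km}. The aim is to cover spacetime by regions on which $u$ agrees with solutions of smaller masses $\m_j$, in such a way that $\sum\m_j^s<\m^s$ for a given $s>2$.

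Away from the bubble, the covering comes from a weighted energy estimate of Morawetz type, in the inward/outward form used by Shen \cite{shen}. Near the bubble, we let $E\to\infty$. The normalised stress-energy tensor then becomes positive semi-definite, since its only negative part involves $u^2$, which is locally $O(E^{1/3})$ in $L^1_x$. The limit may concentrate mass at certain points, and the key step (Proposition \ref{collisions}) is that the squares of these masses sum to at most $1$. The exact constant is needed, since any loss would be repeated at every step of the induction.

To prove this we test the tensor against the Hessian of an optimal transport potential. That idea is due to Serre \cite{serre,serre2}, who used it for gases and hard spheres. The new ingredients are a target measure carried by two light cones, and an isoperimetric inequality for it. The latter extends the Archimedean argument for the plank problem; see \cite{kadets,ak} for related covering theorems. The diffuse part of the limit is handled by an interaction Morawetz functional as in \cite{ckstt}. Such a functional, pairing energy with momentum, was used for \eqref{nlw} in \cite{dodson}.

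\section{Notation}

We write $X\lesssim Y$ for $X\leq CY$, where $C$ may depend on the fixed exponents, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Points of $\R^{1+3}$ are denoted $z=(t,x)$. The symbols $|z|$ and $y\cdot z$ always refer to the Euclidean structure. Closed balls in $\R^3$ and $\R^{1+3}$ are denoted $B(x,r)$ and $\BB(z,r)$. Fix a smooth $\chi:\R^3\to[0,1]$ equal to $1$ on $B(0,3)$ and supported in $B(0,4)$.

For $\zeta=(\zeta_0,\zeta')\in\R^{1+3}$ we write $\zeta\succeq0$ if $\zeta_0\geq|\zeta'|$, and we then put $\m(\zeta):=(\zeta_0^2-|\zeta'|^2)^{1/2}$. This function is increasing for the order $\succeq$. Lorentz transformations are always orthochronous.

\section{Stress-energy, Strichartz, and Morawetz}

Let $u$ be a classical solution. Its stress-energy tensor is the symmetric divergence-free matrix $T$ with entries
$$T^{00}=e:=\tfrac12u_t^2+\tfrac12|\nabla u|^2+\tfrac16u^6,\quad T^{0j}=p_j:=-u_t\partial_ju,\quad T^{ij}=\partial_iu\,\partial_ju+\delta_{ij}L,$$
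where, by \eqref{nlw},
$$L:=\tfrac12u_t^2-\tfrac12|\nabla u|^2-\tfrac16u^6=\tfrac13u^6-\tfrac14\Box(u^2).$$
Direct computation gives
\begin{align}
T(\zeta,\zeta)&=(\zeta'\cdot\nabla u-\zeta_0u_t)^2+(|\zeta'|^2-\zeta_0^2)L,\label{form}\\
\textstyle\sum_jT^{jj}&=e+\tfrac13u^6-\tfrac12\Box(u^2).\label{trace}
\end{align}
We also have the dominant energy condition: $T(\zeta,\tilde\zeta)\geq0$ when $\zeta,\tilde\zeta\succeq0$. In particular $|T^{\mu\nu}|\leq e$. For a unit vector $\omega$, the density $e-\omega\cdot p$ is at least $u^6/6$, and it is conserved with a flux no larger than itself. Hence for compact $F\subset\R^3$,
\begin{equation}\label{speed}
0\preceq\int_F(e,p)(t,x)\,dx\preceq\int_{F+B(0,|t-t'|)}(e,p)(t',x)\,dx.
\end{equation}

The class of classical solutions is invariant under translations, Lorentz transformations and the scaling $u\mapsto\lambda^{1/2}u(\lambda\,\cdot)$. The pair $(E,P):=\int(e,p)\,dx$ transforms as a four-vector, so the \emph{mass} $\m(u):=\m(E,P)$ is invariant under all of these. In every frame and at every time,
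\begin{equation}\label{potential}
\tfrac16\int u^6\,dx\leq E-|P|\leq\m(u)\leq E.
\end{equation}
In particular every nonzero solution has a rest frame, in which $P=0$ and $E=\m(u)$.

For $z=(t,x)$ and $r>0$, the \emph{patch} $u^{z,r}$ is the classical solution whose data at time $t$ are those of $u$ multiplied by $\chi((\cdot-x)/r)$. By finite speed of propagation it equals $u$ on $\BB(z,2r)$, and
\begin{equation}\label{patch}
\m(u^{z,r})\leq E(u^{z,r})\lesssim\int_{B(x,4r)}(e+r^{-2}u^2)(t,y)\,dy.
\end{equation}
For $\Omega\subset\R^{1+3}$, let $\cost(u,\Omega)$ be the infimum of $\sum_j\m(v_j)$ over finite families of classical solutions such that, at each point of $\Omega$, $u$ agrees with one of the $v_j$.

We use three known estimates. The first is the Morawetz inequality \cite{morawetz}
\begin{equation}\label{morawetz}
\iint\frac{u^6}{|x|}\,dx\,dt\lesssim E(u).
\end{equation}
The second is the Strichartz estimate \cite{gv}: if $\Box u=F$ on $I\times\R^3$, $t_0\in I$, $q>2$ and $\frac1q+\frac3r=\frac12$, then
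\begin{equation}\label{strichartz}
\|u\|_{L^q_tL^r_x}+\||\nabla|^{1/2}u\|_{L^4_{t,x}}\lesssim\|\nabla_{t,x}u(t_0)\|_{L^2}+\||\nabla|^{1/2}F\|_{L^{4/3}_{t,x}}.
\end{equation}
The last norm may be replaced by $\|F\|_{L^1_tL^2_x}$. The third is the result of \cite{bg,tao} that
\begin{equation}\label{known}
\sup\{\|u\|_{L^4_tL^{12}_x}:E(u)\leq E\}<\infty\quad\text{for every }E.
\end{equation}
Since $\|\nabla(u^5)\|_{L^2}\lesssim\|u\|_{L^{12}}^4\|\nabla^2u\|_{L^2}$, this and Gronwall's inequality show that $\nabla_{t,x}u\in L^\infty_tH^1_x$ for each classical solution. In particular $e\in L^\infty_tL^3_x$.

We shall estimate the scale-invariant quantity
$$A_s(u):=\int_\R\int_0^\infty\int_{\R^3}\Big(\int_{B(x,r)}u(t,y)^6\,dy\Big)^s\,\frac{dx\,dr\,dt}{r^5}.$$
Let $\mathcal F_s(u)$ be the maximum of $\|u\|_{L^8_{t,x}}^8$ and the supremum of $A_s(u\circ\Lambda)$ over Lorentz transformations $\Lambda$. It is invariant under all the symmetries above.

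\begin{lemma}[Bounded mass]\label{base}
For $s>4/3$ we have
\begin{equation}\label{maximal}
A_s(u)\lesssim\m(u)^{s-4/3}\|u\|_{L^8_{t,x}}^8.
\end{equation}
If $2<s\leq3$, then for every $m>0$
$$\mathcal K(m):=\sup\{\mathcal F_s(u)/\m(u)^s:0<\m(u)\leq m\}<\infty.$$
\end{lemma}

\begin{proof}
Let $f(t,\cdot)$ be the Hardy--Littlewood maximal function of $u(t)^6$. By \eqref{potential}, the innermost integral in $A_s$ is $\lesssim\min(\m(u),r^3f(t,x))$. Integration in $r$ therefore gives $O(\m(u)^{s-4/3}f^{4/3})$, and the maximal inequality yields \eqref{maximal}.

Now let $\m(u)\leq m$. In the rest frame, \eqref{known} and the Sobolev inequality give
$$\|u^5\|_{L^1_tL^2_x}\leq\|u\|^4_{L^4_tL^{12}_x}\|u\|_{L^\infty_tL^6_x}\lesssim_m\m(u)^{1/2}.$$
Hence $\|u\|_{L^8}^8\lesssim_m\m(u)^4$ by \eqref{strichartz}. Apply \eqref{maximal} in each frame to finish.
\end{proof}

\section{Energy bounds away from a bubble}

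For $N>0$ let $\Omega_N:=\{N/2\leq|z|\leq4N\}$. The next lemma shows that this region has small cost when the initial data have little energy at distance about $N$ from the origin, however much energy passes through it later.

\begin{lemma}\label{outer}
Let $u$ be a classical solution of energy $E>0$, and suppose that
$$\lambda=\lambda_N:=\frac1{NE}\int_{|x|\leq12N}|x|\Big(e+\frac{u^2}{|x|^2}\Big)(0,x)\,dx$$
lies in $(0,\frac12]$. Then $\cost(u,\Omega_N)\lesssim E\lambda^{1/2}\log(1/\lambda)$.
\end{lemma}

\begin{proof}
Replace $u$ by $u^{0,3N}$. This does not change $u$ on $\Omega':=\{N/4\leq|z|\leq5N\}$, and the new energy is $O(E)$ by Hardy's inequality. We give the formulae for $t\geq0$; those for $t\leq0$ follow by time reversal.

\emph{Step 1: a weighted estimate.} In polar coordinates put $w:=ru$, $\partial_\pm:=\partial_t\pm\partial_r$, and
\begin{gather*}
e_\pm:=\tfrac14\int_{S^2}(\partial_\pm w)^2,\qquad
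e_0:=\int_{S^2}\frac{|\nabla_\omega w|^2}{4r^2}+\frac{w^6}{12r^4},\\
Z:=\int_{S^2}\frac{|\nabla_\omega w|^2}{2r^3}+\frac{w^6}{3r^5}\geq\frac{2e_0}r.
\end{gather*}
The equation $\partial_+\partial_-w=r^{-2}\Delta_\omega w-r^{-4}w^5$ gives
\begin{equation}\label{null}
\partial_-e_++\partial_+e_0=-Z,\qquad\partial_+e_-+\partial_-e_0=Z.
\end{equation}
With $a:=t+r+\lambda N$ and $b:=|t-r|+\lambda N$, it follows that
$$\partial_-(ae_++be_0)+\partial_+(be_-+ae_0)=-(a-b)Z+4\cdot1_{r<t}\,e_0\leq0.$$
At $r=0$ we have $a=b$, $e_+=e_-$ and $e_0=0$, so there is no boundary term. Estimating the data by the definition of $\lambda$, we obtain
\begin{equation}\label{weighted}
\int_0^\infty ae_++be_-+(a+b)e_0\,dr\lesssim\lambda NE\qquad(t\geq0).
\end{equation}

Next multiply the first identity in \eqref{null} by $g(t-r)$, where $g$ decreases linearly from $1$ to $0$ across an interval $I$, and integrate over $t\geq N/10$. The boundary term at $r=0$ has a favourable sign, so \eqref{weighted} gives
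\begin{equation}\label{flux}
\iint_{t\geq N/10,\ t-r\in I}e_+\,dr\,dt\lesssim|I|\lambda E.
\end{equation}
Finally, $w$ vanishes at $r=0$ and $b\leq a$. The Cauchy--Schwarz and Hardy inequalities, with \eqref{weighted}, give for $r,t\leq5N$
\begin{equation}\label{hardy}
\|w(t,r)\|_{L^2(S^2)}^2\lesssim\lambda NE\log\frac1\lambda,\qquad
\int_{|x|\leq t/2}\frac{u^2}{|x|^2}\,dx\lesssim\frac{\lambda NE}t.
\end{equation}

\emph{Step 2: layers.} Define
$$H:=\frac Nb(\partial_+u)^2+\frac bN(\partial_-u)^2+\frac{|\nabla_\omega u|^2}{r^2}+u^6+\frac{u^2}{Nb}.$$
We claim that for each dyadic $D$ with $\lambda\lesssim D\lesssim1$,
\begin{equation}\label{layer}
\int_{\Omega'\cap\{b\sim DN\}}H\,dz\lesssim\lambda NE\log(1/\lambda).
\end{equation}
Note that $a\sim N$ on $\Omega'$ and $r\partial_\pm u=\partial_\pm w\mp u$. The contributions of $e_-$ and $e_0$ are controlled by \eqref{weighted}, as is that of $e_+$ where $b\geq N/100$. Where $b\leq N/100$ we have $t\geq N/10$, and we use \eqref{flux} for $e_+$. The term $u^2/(Nb)$ is controlled by the first bound in \eqref{hardy}, since the layer has radial thickness $O(DN)$. There remains a term $O(u^2/(Dr^2))$. For $r\geq t/2$ it is $O(u^2/(Nb))$. For $r\leq t/2$ we have $D\sim1$ and $t\sim N$, and the second bound in \eqref{hardy} applies. This proves \eqref{layer}.

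\emph{Step 3: boosted patches.} At $z\in\Omega'$ put $\gamma:=(N/b)^{1/2}$. Consider the Lorentz frame formed by $\frac12(\gamma\partial_+\pm\gamma^{-1}\partial_-)$ and two angular unit vectors, using any radial direction if $x=0$. Let $Q_z$ be the ball about $z$ of radius $\rho:=c(Nb)^{1/2}$ for the Euclidean norm of this frame, where $c$ is a small absolute constant. It extends $O(cN)$ along $\partial_+$, $O(cb)$ along $\partial_-$, and $O(c\sqrt{Nb})$ in the angular directions.

If $|x|,|t|\geq N/20$, then on a fixed dilate of $Q_z$ the function $b$ changes by $O(cb)$ and $x/|x|$ changes by $O(c/\gamma)$. The frames at the points of this dilate thus differ from the frame at $z$ by bounded Lorentz transformations. In the remaining case $b\sim N$, and the same conclusion is immediate. The Vitali argument therefore covers $\Omega_N$ by finitely many balls $Q_z$ whose dilates $5Q_z$ lie in $\Omega'$ and have bounded overlap.

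In the frame at $z$, consider the patches of radius $\rho$ centred at the time translates of $z$ by at most $\rho$. Each agrees with $u$ on $Q_z$. Averaging \eqref{patch} over the translation shows that one of them has mass $\lesssim\rho^{-1}\int_{5Q_z}H$. Summing, and using \eqref{layer},
$$\cost(u,\Omega_N)\lesssim\int_{\Omega'}\frac{H\,dz}{\sqrt{Nb}}\lesssim\sum_{D\gtrsim\lambda}\frac{\lambda E\log(1/\lambda)}{\sqrt D}\lesssim E\lambda^{1/2}\log\frac1\lambda.\qedhere$$
\end{proof}

\section{An isoperimetric inequality on light cones}

We start with a lemma in $\R^3$. When the convex set is a slab, the underlying fact is Archimedes' formula for the area of a spherical zone. The case of a single sphere concentric with an inscribed ball is discussed in \cite[Section 6]{ak}.

\begin{lemma}\label{archimedes}
Let $K\subset\R^3$ be the intersection of two distinct balls $B_i=B(c_i,r_i)$, $i=1,2$, and finitely many closed half-spaces. If $K$ has inradius $\rho$, then
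$$\sum_{i=1,2}\frac{\operatorname{area}(K\cap\partial B_i)}{r_i}\leq4\pi\rho.$$
\end{lemma}

\begin{proof}
We may assume $\rho>0$, as otherwise $K$ lies in a plane. Discard any of the defining sets that contains another; a discarded sphere meets $K$ in at most one point. For $0\leq\tau<\rho$, let $K_\tau$ be obtained by moving all the defining spheres and planes inward by $\tau$. Put
$$U_i(\tau):=\{\omega\in S^2:c_i+(r_i-\tau)\omega\in K_\tau\},\qquad\Xi(\tau):=\sum_i(r_i-\tau)|U_i(\tau)|.$$
Then $\Xi(0)$ is the quantity to be bounded. Moreover $\Xi(\tau)\to0$ as $\tau\to\rho$, because $K_\rho$ lies in a plane. It suffices to show that $\Xi$ is locally Lipschitz with $-\Xi'\leq4\pi$ almost everywhere.

The set $U_i$ is cut out by finitely many conditions $\omega\cdot n\leq\kappa(\tau)$, with $n$ a fixed unit vector. A half-space $\{y\cdot n\leq h\}$ gives
$$\kappa=\frac{h-\tau-c_i\cdot n}{r_i-\tau},\qquad-(r_i-\tau)\kappa'=1-\kappa.$$
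The other ball $B_j$ gives, with $d:=|c_i-c_j|$ and $n:=(c_i-c_j)/d$,
$$\kappa=\frac{(r_j-\tau)^2-(r_i-\tau)^2-d^2}{2d(r_i-\tau)},\qquad-(r_i-\tau)\kappa'=\frac{r_j-r_i}d-\kappa.$$
By Archimedes' formula, $|U_i|$ is a Lipschitz function of the numbers $\kappa$. For all but finitely many $\tau$, the circles $\{\omega\cdot n=\kappa\}$ are distinct and do not degenerate to points. The derivative of $|U_i|$ with respect to $\kappa$ is then the angle $\alpha$, measured about the axis $n$, of the part of this circle that bounds $U_i$.

Thus $-\Xi'$ equals $\sum_i|U_i|$ plus one term for each circular edge of $K_\tau$. An edge between a sphere and a plane contributes $\alpha(1-\kappa)$. The edge between the two spheres is counted from both sides, and the terms $\pm(r_j-r_i)/d$ cancel. In both cases the contribution is $\alpha\,(\omega'-\omega)\cdot n$, where $\omega$ and $\omega'$ are the outer normals of the two faces along the edge. By Archimedes' formula again, this is the area swept out by the meridian arcs from $\omega$ to $\omega'$. These arcs consist of outer normals to $K_\tau$ at points of the edge.

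So $-\Xi'$ is a sum of areas of sets of outer normals, taken at disjoint parts of $\partial K_\tau$. Almost every direction is normal to a convex body at just one point. Hence $-\Xi'\leq4\pi$.
\end{proof}

Let $\Diamond:=\{(y_0,y'):|y_0|+|y'|\leq1\}$. On each of the two light cones that bound $\Diamond$ take the Lorentz invariant measure $dy'/(4\pi|y'|)$, and let $\nu$ be the resulting measure on $\partial\Diamond$. It is a probability measure and gives no mass to hyperplanes. Write $H_A(\zeta):=\max_{y\in A}y\cdot\zeta$ for the support function of a compact set $A$.

\begin{lemma}[Isoperimetric inequality]\label{iso}
Let $A\neq\emptyset$ be the intersection of $\Diamond$ with finitely many closed half-spaces. Let $\sigma^+,\sigma^-$ be finite positive measures on $S^2$ with $\int(1,\xi)\,d\sigma^\pm(\xi)=\zeta$, where $\mu:=\m(\zeta)>0$. Then
$$\int H_A(1,\xi)\,d\sigma^++\int H_A(-1,-\xi)\,d\sigma^-\geq2\mu\,\nu(A)^{1/2}.$$
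\end{lemma}

\begin{proof}
Apply a Lorentz transformation taking $\zeta$ to $(\mu,0)$, and apply its inverse transpose to $\Diamond$, $A$ and $\nu$. Rescale the transformed null vectors to the form $(1,\xi)$, absorbing the factors in $\sigma^\pm$. Since $H_A$ is homogeneous, the two integrals are unchanged; call them $\mu a^+$ and $\mu a^-$. Now $\sigma^\pm$ have total mass $\mu$ and barycentre $0$.

If the slice $A_\tau:=\{y':(\tau,y')\in A\}$ contains a ball $B(c,\rho)$, then
$$H_A(\pm1,\pm\xi)\geq\pm\tau\pm c\cdot\xi+\rho.$$
Integrating gives $\rho\leq\min(a^+-\tau,\,a^-+\tau)$. In particular $a^++a^-\geq0$.

Each slice of the transformed diamond is an intersection of two balls, which are distinct for all but at most one $\tau$. By the invariance of the cone measures, $\nu$ is still given on each slice by $d\tau\,dS/(4\pi r_i)$ on the sphere of radius $r_i$. Lemma \ref{archimedes} therefore gives
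$$\nu(A)\leq\int_\R\min(a^+-\tau,\,a^-+\tau)_+\,d\tau=\tfrac14(a^++a^-)^2.\qedhere$$
\end{proof}

\section{The large energy limit}

In this section $u_n$ is a sequence of classical solutions with energies $E_n\to\infty$. By the conservation laws, $E_n^{-1}(e_n,p_n)(t)$ tested against any $C^\infty_c$ function is Lipschitz in $t$, uniformly in $n$. After passing to a subsequence we thus have, against $C_c$ functions,
$$E_n^{-1}T[u_n]\rightharpoonup\bT,\qquad E_n^{-1}(e_n,p_n)(t)\rightharpoonup\bP_t=(\be_t,\bp_t)\quad\text{for every }t.$$
For $z=(t,x)$ define
$$\mu(z,r):=\m\big(\bP_t(B(x,r))\big),\qquad\mu(z):=\m\big(\bP_t(\{x\})\big)=\lim_{r\to0}\mu(z,r).$$

\begin{lemma}\label{limit}
The measure $\bT$ is divergence-free and positive semi-definite, and
$$|\bT^{\mu\nu}|\leq\bT^{00}=\be_t\,dt,\qquad\be_t(\R^3)\leq1,\qquad\textstyle\sum_j\bT^{jj}\geq\bT^{00}.$$
The measures $\bP_t$ satisfy \eqref{speed}. Moreover
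\begin{gather}
\mu(z',r)\leq\mu(z,r+2|z-z'|),\label{usc}\\
\limsup_{n\to\infty}E_n^{-1}\m(u_n^{z,r})\leq\mu(z,4r).\label{patchlimit}
\end{gather}
\end{lemma}

\begin{proof}
By H\"older's inequality,
\begin{equation}\label{smallsquare}
\int_{B(x,r)}u_n^2\lesssim r^2E_n^{1/3},
\end{equation}
so $E_n^{-1}\Box(u_n^2)\to0$ in distributions. Now \eqref{trace} gives the trace inequality, and \eqref{form} gives $\bT(\zeta,\zeta)\geq0$ when $|\zeta'|\geq|\zeta_0|$. For other $\zeta$ this follows from the dominant energy condition.

To pass \eqref{speed} to the limit, apply it to the positive measures $e_n-\omega\cdot p_n$ on neighbourhoods of $F$, and then shrink the neighbourhoods. Inequality \eqref{usc} follows from \eqref{speed}.

Finally let $\tilde\chi$ be the cutoff defining the patch. By \eqref{smallsquare}, the patch has energy at most $\int\tilde\chi^2e_n+O(E_n^{2/3})$ and momentum $\int\tilde\chi^2p_n+O(E_n^{2/3})$. Since $\int\tilde\chi^2d\bP_t\preceq\bP_t(B(x,4r))$, we get \eqref{patchlimit}.
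\end{proof}

\begin{lemma}[Interaction estimate]\label{interaction}
For every $\ell>0$ we have $\sum_{z\in\ell\Z^4}\mu(z,4\ell)^2\lesssim1$.
\end{lemma}

\begin{proof}
Rescale so that $\ell=1$; we may assume $\bT\neq0$. Convolve $\bT$ with a probability density proportional to $\exp(-\sqrt{1+|z|^2})$, and denote the resulting entries by $e$, $p_j$ and $T^{ij}$. Then $e>0$, $\int e\,dx\leq1$, and all first derivatives of these entries are $O(e)$. Put $v:=p/e$ and $\Sigma:=(T^{ij})-e\,v\otimes v$. By Lemma \ref{limit},
$$\Sigma\geq0,\qquad\operatorname{tr}\Sigma\geq e(1-|v|^2).$$
Let $\omega:=(x-y)/|x-y|$ and $\Pi:=I-\omega\otimes\omega$. The functional
$$\mathcal M(t):=\iint e(t,y)\,p(t,x)\cdot\omega\,dx\,dy$$
obeys $|\mathcal M|\leq1$. The conservation laws and symmetrisation give
$$\mathcal M'=\iint\Big(e(y)\,\Pi:\Sigma(x)+\tfrac12e(x)e(y)\,|\Pi(v(x)-v(y))|^2\Big)\frac{dx\,dy}{|x-y|}.$$
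Since $e(y)\sim e(x)$ for $|x-y|\leq1$, this is $\gtrsim\int e\operatorname{tr}\Sigma\,dx$. Hence
$$\iint(e^2-|p|^2)\,dx\,dt\lesssim1.$$
On the unit cube centred at $z=(t,x)$, \eqref{speed} gives $(e,p)\succeq c\,\bP_t(B(x,4))$ with $c>0$ absolute. So $e^2-|p|^2\gtrsim\mu(z,4)^2$ there. Now sum over the cubes.
\end{proof}

For point masses we need the sharp constant.

\begin{proposition}[Collision inequality]\label{collisions}
We have $\sum_{z\in\R^{1+3}}\mu(z)^2\leq1$.
\end{proposition}

\begin{proof}
Take finitely many distinct points $z_i$ with $\mu_i:=\mu(z_i)>0$, and put $c_i:=\mu_i^2/\sum_j\mu_j^2$.

\emph{Step 1: a convex weight.} The function
$$(\beta_i)\mapsto\int\max_i(y\cdot z_i-\beta_i)\,d\nu(y)+\sum_ic_i\beta_i$$
is convex, and is coercive modulo the addition of a common constant to the $\beta_i$. It is differentiable because $\nu$ gives no mass to hyperplanes. At a minimum, the cells
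$$A_i:=\{y\in\Diamond:y\cdot z_i-\beta_i\geq y\cdot z_j-\beta_j\text{ for all }j\}$$
therefore satisfy $\nu(A_i)=c_i$. Define
$$\phi(z):=\max_{y\in\Diamond}\Big(y\cdot z-\max_j(y\cdot z_j-\beta_j)\Big).$$
This function is convex, its gradient lies in $\Diamond$, and
\begin{equation}\label{corner}
\phi(z_i)=\beta_i,\qquad\phi(z_i+\zeta)\geq\beta_i+H_{A_i}(\zeta).
\end{equation}

Let $\tilde\phi$ be a mollification of $\phi$. The measure $\bT:D^2\tilde\phi$ is nonnegative, and it is the divergence of $\bT\nabla_{t,x}\tilde\phi$. The flux of this field through any time slice is at most $1$ in magnitude, since $|\partial_t\tilde\phi|+|\nabla\tilde\phi|\leq1$ and $|\bp_t|\leq\be_t$. Inserting the cutoff $\chi(x/R)$ and letting $R\to\infty$, we conclude that
\begin{equation}\label{total}
\int_{\R^{1+3}}\bT:D^2\tilde\phi\leq2.
\end{equation}

\emph{Step 2: the rays at a collision.} Fix $i$, translate $z_i$ to the origin, and write $\bP_0(\{0\})=(E_*,P_*)$. If $f$ is smooth and compactly supported in $x$, then in the sense of distributions in $t$,
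\begin{equation}\label{second}
\frac d{dt}\int f\,d\be_t=\int\partial_\mu f\,\bT^{0\mu},\qquad\frac{d^2}{dt^2}\int f\,d\be_t=\int\bT:D^2f.
\end{equation}
Put $\chi_h:=\chi(\cdot/h)$. By \eqref{speed}, for each fixed $\kappa>0$,
\begin{equation}\label{annulus}
\sup_{|t|\leq h}\be_t\{(1+\kappa)h\leq|x|\leq4h\}\leq\be_0\{\kappa h\leq|x|\leq5h\}\to0\quad\text{as }h\to0.
\end{equation}
So the terms in \eqref{second} in which a derivative falls on $\chi_h$ are negligible. Take $f=\chi_h$, $\chi_hx_j$ and $\chi_h|x|^2$, using the trace inequality in the last case. For $|t|\leq h$ this gives
\begin{gather*}
\int\chi_h\,d\be_t=E_*+o(1),\qquad\int\chi_hx\,d\be_t=tP_*+o(h),\\
\int\chi_h|x|^2\,d\be_t\geq t^2E_*-o(h^2).
\end{gather*}
Push $\chi_h\be_{\pm h}$ forward by $x\mapsto\xi=\pm x/h$. Along a sequence $h\to0$, which we choose to work for all $i$, these measures converge to limits $\sigma_i^\pm$. By \eqref{annulus} the limits are supported in $|\xi|\leq1$. They also satisfy
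$$\int(1,\xi)\,d\sigma_i^\pm=(E_*,P_*),\qquad\int|\xi|^2\,d\sigma_i^\pm\geq E_*.$$
Hence they are supported on $S^2$.

\emph{Step 3: the contribution of a collision.} Put $\Phi(t):=\int\chi_h(\phi-\beta_i)\,d\be_t$. Then $\Phi(0)=o(h)$, and so \eqref{corner} gives
$$\frac{\Phi(h)+\Phi(-h)-2\Phi(0)}h\geq\int H_{A_i}(1,\xi)\,d\sigma_i^++\int H_{A_i}(-1,-\xi)\,d\sigma_i^--o(1).$$
By Lemma \ref{iso}, the right side is at least $2\mu_i\sqrt{c_i}-o(1)$.

Now replace $\phi$ by $\tilde\phi$, mollified at scale $h^2$. This changes the left side by $O(h)$. By \eqref{second} and \eqref{annulus}, the left side is then at most
$$\int_{|t|\leq h,\ |x|\leq4h}\bT:D^2\tilde\phi+o(1).$$
For small $h$ these regions are disjoint for different $i$. Summing, and using \eqref{total}, we get $\sum_i\mu_i\sqrt{c_i}\leq1$. This is the inequality $\sum_i\mu_i^2\leq1$.
\end{proof}

\begin{remark}\label{beams}
Consider $J$ light rays moving along a line in one direction and $J$ in the other, each with energy $1/(2J)$. Their stress-energy tensor has the positivity, trace and causality properties of Lemma \ref{limit}. It can have $J^2$ crossings, each of mass $1/J$. So neither the constant nor the exponent in Proposition \ref{collisions} can be lowered using these properties alone.
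\end{remark}

\section{Proof of main theorem}

We will deduce Theorem \ref{main} from the following invariant estimate.

\begin{theorem}\label{invariant}
Let $2<s\leq3$. Then $\mathcal F_s(u)\leq C_s\,\m(u)^s$ for every classical solution $u$.
\end{theorem}

Fix such an $s$. The inductive step is a covering statement.

\begin{proposition}[Main inductive step]\label{cover}
There is $\theta=\theta(s)<1$ with the following property. Let $u_n$ be classical solutions with zero momentum and energies $E_n\to\infty$. After translating and rescaling each $u_n$ and passing to a subsequence, we can find $\kappa>0$ and a countable family $\mathcal O$ of closed subsets of $\R^{1+3}$, both independent of $n$, such that:
\begin{enumerate}
\item[(a)] any set that contains a point $z$ and has diameter at most $\kappa(1+|z|)$ lies in a member of $\mathcal O$;
\item[(b)] $\sum_{\Omega\in\mathcal O}\cost(u_n,\Omega)^s\leq\theta E_n^s$ for all $n$.
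\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta>0$ be small depending on $s$. Consider the radii of the balls that, at some time, contain energy at least $(1-\delta)E_n$ of $u_n$. Their infimum is finite, and it is positive because $e_n\in L^\infty_tL^3_x$. After translating and rescaling, we may thus assume that
\begin{equation}\label{bubble}
\int_{B(0,1)}e_n(0)\geq(1-\delta)E_n,\qquad\int_{B(x,1/2)}e_n(t)<(1-\delta)E_n\quad\text{for all }t,x.
\end{equation}
Let $R\sim1/\delta$ be a power of $2$.

\emph{The region $|z|\geq R$.} Include in $\mathcal O$ the sets $\Omega_N$ for dyadic $N\geq R$. We have
$$\sum_{N\geq R}\frac{|x|}N1_{|x|\leq12N}\lesssim\min\Big(1,\frac{|x|}R\Big).$$
Hardy's inequality, on $\R^3$ and on $\{|x|\geq1\}$, together with \eqref{bubble}, then shows that the numbers $\lambda_N>0$ of Lemma \ref{outer} satisfy $\sum_{N\geq R}\lambda_N\lesssim\delta$. That lemma gives
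\begin{equation}\label{far}
\sum_{N\geq R}\cost(u_n,\Omega_N)^s\lesssim E_n^s\sum_{N\geq R}\lambda_N^{1+\frac{s-2}4}\lesssim\delta^{1+\frac{s-2}4}E_n^s.
\end{equation}
We fix $\delta$ so small that the sum is at most $\frac14(s-2)\delta E_n^s$.

\emph{The collisions.} Pass to the limit of the previous section. By \eqref{bubble}, $\mu(z)\leq1-\delta$ for all $z$. Let $\eta>0$ be small. By Proposition \ref{collisions}, only finitely many points $z_i$ have $\mu(z_i)>\eta$, and
$$\sum_i\mu(z_i)^s\leq(1-\delta)^{s-2}\leq1-(s-2)\delta.$$
Choose $r>0$ with
\begin{equation}\label{atoms}
\sum_i\mu(z_i,4r)^s\leq1-(s-2)\delta+\eta,
\end{equation}
and include the balls $\BB(z_i,2r)$ in $\mathcal O$.

\emph{The remainder.} Let $Y$ be the compact set of $z$ with $|z|\leq R$ and $|z-z_i|\geq r$ for all $i$. On $Y$ we have $\mu(z)\leq\eta$. By \eqref{usc} and compactness, there is $\ell>0$ such that $\mu(z,4\ell)\leq2\eta$ whenever $z$ lies within $\ell$ of $Y$. Let $Y_\ell$ be the finite set of such $z$ in $\ell\Z^4$, and include the balls $\BB(z,2\ell)$, $z\in Y_\ell$, in $\mathcal O$. By Lemma \ref{interaction},
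\begin{equation}\label{diffuse}
\sum_{z\in Y_\ell}\mu(z,4\ell)^s\lesssim\eta^{s-2}.
\end{equation}

Every point of $\R^{1+3}$ lies within $\ell$ of $\ell\Z^4$, so (a) holds for sufficiently small $\kappa$. On each of the finitely many balls in $\mathcal O$, the solution $u_n$ agrees with a single patch, whose mass is bounded by \eqref{patchlimit}. Taking $\eta$ small and adding \eqref{far}, \eqref{atoms} and \eqref{diffuse}, we obtain (b) for all large $n$, with $\theta:=1-\frac12(s-2)\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{invariant}]
Suppose that the finite, nondecreasing function $\mathcal K$ of Lemma \ref{base} is unbounded. Choose $u_n$, each in its rest frame, with energy $E_n\leq n$ and
\begin{equation}\label{extremal}
\mathcal F_s(u_n)\geq(1-\tfrac1n)\mathcal K(n)E_n^s.
\end{equation}
Since $\mathcal K(E_n)\geq(1-\frac1n)\mathcal K(n)$, we have $E_n\to\infty$. Apply Proposition \ref{cover}.

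By (b), each cost is less than $E_n$. In computing it we may therefore restrict to solutions $v_j$ of mass at most $n$, which obey $\mathcal F_s(v_j)\leq\mathcal K(n)\m(v_j)^s$. It follows that
$$\int_\Omega u_n^8\leq\mathcal K(n)\cost(u_n,\Omega)^s\qquad(\Omega\in\mathcal O).$$
The sets $\Omega$ cover spacetime, so $\|u_n\|_{L^8}^8\leq\theta\mathcal K(n)E_n^s$.

Next consider $A_s$ in another frame, obtained by a boost of rapidity $\log\Gamma\geq0$ and a rotation. It is an integral over the discs $\{t\}\times B(x,r)$ of that frame.

On $\Omega\in\mathcal O$ we have $u_n^6\leq\sum_jv_j^6$. By Minkowski's inequality, the discs contained in $\Omega$ contribute at most $\mathcal K(n)(\sum_j\m(v_j))^s$. Hence the discs that lie in some member of $\mathcal O$ contribute at most $\theta\mathcal K(n)E_n^s$ in all.

A disc of radius $r$ has diameter at most $2\Gamma r$ in the rest frame. If it lies in no member of $\mathcal O$, then by (a) we have $2\Gamma r>\kappa(1+|z|)$ for every point $z$ of the disc, written in rest frame coordinates. In the boosted frame $E-|P|=E_n/\Gamma$, so by \eqref{potential} the integral of $u_n^6$ over any disc is at most $6E_n/\Gamma$. By Fubini's theorem and \eqref{morawetz}, these discs contribute
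$$\lesssim\Big(\frac{E_n}\Gamma\Big)^{s-1}\int u_n(z)^6\int_{\kappa(1+|z|)/(2\Gamma)}^\infty\frac{dr}{r^2}\,dz\lesssim\kappa^{-1}\Gamma^{2-s}E_n^s\leq\kappa^{-1}E_n^s.$$

We have shown that $\mathcal F_s(u_n)\leq(\theta\mathcal K(n)+C/\kappa)E_n^s$. For large $n$ this contradicts \eqref{extremal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Finite energy solutions are limits in $C^0_t\dot H^1_x$, locally in time, of classical ones. By Fatou's lemma it suffices to treat classical solutions. Theorem \ref{invariant} and \eqref{potential} give
\begin{equation}\label{both}
\|u\|_{L^8_{t,x}}^8\lesssim_\eps E^{2+\eps},\qquad A_s(u)\lesssim E^s\quad\text{for all }s>2,
\end{equation}
where for $s>3$ we use $A_s\leq(6E)^{s-3}A_3$.

The Muckenhoupt--Wheeden inequality \cite{mw} bounds the $L^q$ norm of a Riesz potential by that of the fractional maximal function. For $0<\alpha<3$ and $1<q<\infty$ it implies
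$$\big\||\nabla|^{-\alpha}|f|\big\|_{L^q(\R^3)}^q\lesssim\int_{\R^3}\int_0^\infty\Big(r^{\alpha-3}\int_{B(x,r)}|f|\Big)^q\,\frac{dr}r\,dx.$$
Apply this with $f=u^6$, exponent $s$, and $\alpha=3-4/s$. Apply it also with $f=u$ and $\alpha=1/2-4/q$, using H\"older's inequality on $B(x,r)$. We get
$$\big\||\nabla|^{\frac4s-3}(u^6)\big\|_{L^s_{t,x}}^s\lesssim A_s(u),\qquad\big\||\nabla|^{\frac4q-\frac12}u\big\|_{L^q_{t,x}}^q\lesssim A_{q/6}(u).$$
With \eqref{both}, this proves (i).

The interaction term in (ii) is a constant multiple of $\||\nabla|^{-1}(u^6)\|_{L^2_{t,x}}^2$, and so is $\lesssim A_2(u)$. By \eqref{maximal} and \eqref{both}, $A_{3/2}(u)\lesssim E^4$. H\"older's inequality between $A_{3/2}$ and $A_{2+\eps}$ then gives $A_2(u)\lesssim E^{2+O(\eps)}$. This proves (ii).

For (iii), split $\R$ into $O(E^{2+\eps})$ intervals on each of which $\|u\|_{L^8_{t,x}}$ is at most a small absolute constant. The fractional Leibniz rule gives
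$$\||\nabla|^{1/2}(u^5)\|_{L^{4/3}_{t,x}}\lesssim\|u\|_{L^8_{t,x}}^4\||\nabla|^{1/2}u\|_{L^4_{t,x}}.$$
So on each interval all the norms in \eqref{strichartz} are $O(E^{1/2})$. Interpolating between $L^8_{t,x}$ and such a norm with time exponent close to $2$, we find on each interval that
$$\|u\|_{L^q_tL^r_x}^q\lesssim E^{\frac{8-q}6+\eps}.$$
Summing over the intervals proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{lower}]
Take the data $(a\chi,0)$ with $a:=cE^{1/6}$, where $c$ is small enough that the energy is at most $E$. For $|t|\leq1$ and $|x|\leq2$, finite speed of propagation gives $u=af(a^2t)$. Here $f$ is the periodic solution of $f''+f^5=0$ with $f(0)=1$, $f'(0)=0$.

Since $\int_0^1|f(a^2t)|^k\,dt\gtrsim_k1$ uniformly in $a$, the two terms in \eqref{quadratic} are $\gtrsim a^8$ and $\gtrsim a^{12}$. Pairing $u(t)$ and $u(t)^6$ with a fixed bump function supported in $B(0,2)$ shows that the norms in \eqref{optimal} are $\gtrsim a$ and $\gtrsim a^6$.

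For the last claim, fix a classical solution $v$ of energy at most $1$ with $v(0)\neq0$, and let $J:=\lfloor E\rfloor$. Consider the translates $v(t-j,x-x_j)$ for $1\leq j\leq J$. If the $x_j$ are far enough apart, these have disjoint supports for $0\leq t\leq J+1$. On that time interval their sum solves \eqref{nlw}, and it extends to a classical solution $u$ of energy at most $E$. Each interval $[j,j+1]$ contributes $\gtrsim1$ to $\|u\|_{L^4_tL^{12}_x}^4$, which is therefore $\gtrsim E$.
\end{proof}

\end{document}
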